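\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\BB}{\mathbb{B}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\Id}{\textup{Id}}
\newcommand{\loc}{\textup{loc}}
\newcommand{\Nak}{\textup{Nak}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\db}{\bar{\partial}}
\newcommand{\ddbar}{\sqrt{-1}\partial\bar{\partial}}
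\newcommand{\inner}[1]{\langle#1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{{\itshape\underline{Step #1.}}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\title{Optimal $L^2$ Extensions on Complete K\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the optimal $L^2$ extension theorems of openness type of Xu and Zhou hold on every complete K\"ahler manifold, with the same constants and with no pseudoconvexity assumption.

We then drop the assumption that the section is given on a sublevel set, and obtain the optimal Ohsawa--Takegoshi theorem on complete K\"ahler manifolds. It applies to submanifolds of any dimension, and to the non-reduced subspaces defined by arbitrary quasi-psh weights. The new ingredients are a $\db$-equation of higher degree on the product with an elliptic curve, and a closedness property of multiplier ideal sheaves.
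\end{abstract}

\subjclass[2020]{32D15, 32A36, 32U05, 32Q15, 32W05}

\maketitle

\section{Introduction}

The theorem of Ohsawa--Takegoshi \cite{OT} extends $L^2$ holomorphic functions from a hyperplane to a bounded pseudoconvex domain. Its optimal form is due to B\l ocki \cite{Bl13} and Guan--Zhou \cite{GZ}, and it was carried over to weakly pseudoconvex K\"ahler manifolds by Cao \cite{Cao} and Zhou--Zhu \cite{ZZ18,ZZ20}. In an extension problem of \textbf{openness type}, the section is prescribed on a sublevel set of a function $\psi$ and only its behaviour along the poles of $\psi$ must be kept. Generalizing a result of B\l ocki \cite{Bl14}, Xu and Zhou found the optimal estimate for this problem.

\begin{theorem}[{\cite[Theorem 1.3]{XZ1}}] \label{Thm:XZ}
Let $(E,h)$ be a Hermitian holomorphic vector bundle on a weakly pseudoconvex K\"ahler manifold $\Omega$. Suppose that the quasi-psh functions $\varphi$ and $\psi<0$ satisfy $\ddbar\varphi\geq\rho$ and $\ddbar\psi\geq\gamma\geq0$, where $\rho,\gamma$ are continuous and $\sqrt{-1}\Theta(E,h)+(\rho+\gamma)\otimes\Id_E\geq_\Nak0$. If $a<0$, then every holomorphic section $f$ of $K_\Omega\otimes E$ on $\{\psi<a\}$ that is $L^2$ for $e^{-\varphi}$ agrees modulo $\calI(\varphi+\psi)$ with a global holomorphic section $F$ such that
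\[
\int_\Omega|F|^2e^{-\varphi}\leq e^{-a}\int_{\{\psi<a\}}|f|^2e^{-\varphi}.
\]
\end{theorem}

We omit the volume form $dV_\omega$ from integrals; for a section $F$ of $K_\Omega\otimes E$, the measure $|F|^2_{\omega,h}dV_\omega$ does not depend on the Hermitian metric $\omega$. In the recent sequel \cite{XZ2}, Xu and Zhou allow $\psi$ to be only quasi-psh, and the manifold is again weakly pseudoconvex.

Since Demailly's work \cite{De82}, the natural setting for $L^2$ estimates of $\db$ has been the class of manifolds carrying a complete K\"ahler metric. It contains the weakly pseudoconvex K\"ahler manifolds, all their unramified coverings, and many non-pseudoconvex domains. This suggests the following problem:
\begin{quotation}
\itshape Do the optimal $L^2$ extension theorems, of openness type and of Ohsawa--Takegoshi type, hold on every complete K\"ahler manifold?
\end{quotation}
The closest result we know is due to Chen--Wu--Wang \cite[Theorem 1.3]{CWW}. They proved $L^2$ extension from a \emph{single point} of a bounded complete K\"ahler domain in $\CC^n$, with a constant depending on $n$ and on the diameter. We answer both parts of the problem affirmatively.

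\medskip

Throughout, $\Omega$ is a connected complex manifold of dimension $n$ such that
\begin{quotation}
\itshape $\Omega$ is the union of an increasing sequence of open subsets, each of which carries a complete K\"ahler metric. \hfill\upshape (K)
\end{quotation}
In contrast with the condition $(\star)$ of \cite[Section 3]{XZ1}, these subsets need not be relatively compact. Thus every complete K\"ahler manifold satisfies (K). We fix a holomorphic vector bundle $E$ with a smooth Hermitian metric $h$, and quasi-psh functions $\varphi$ and $\psi<A$, not identically $-\infty$, where $A\in(-\infty,+\infty]$. We write
\[
\Phi:=\varphi+\psi,\qquad \Omega_t:=\{\psi<t\}.
\]
The curvature condition below is that of \cite{XZ2}, and the conditions on the gain go back to \cite{GZ}.

\begin{definition}
For $\delta>0$, the condition $(\mathrm H_\delta)$ means that there are continuous real $(1,1)$-forms $\gamma_1,\gamma_2$ with
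\[
\ddbar\Phi\geq\gamma_1,\quad \ddbar(\Phi+\delta^{-1}\psi)\geq\gamma_2,\quad
\sqrt{-1}\Theta(E,h)+\gamma_i\otimes\Id_E\geq_\Nak0 .
\]
In $(\mathrm H_0)$, the requirements involving $\gamma_2$ are replaced by ``$\psi$ is psh''. Note that $(\mathrm H_0)$ implies $(\mathrm H_\delta)$ for every $\delta>0$.
\end{definition}

\begin{definition}
Let $\delta\geq0$. Let $c>0$ be a smooth integrable function on $(-\infty,A)$, non-decreasing near $-\infty$, with $\varliminf_{t\to-\infty}c(t)e^{-t}>0$. If $\delta>0$, assume that $c$ has a finite limit $c(A)$ at $A$. We call $c$ a \textbf{$\delta$-gain} if the functions
\[
P(t):=\delta c(A)+\int_t^Ac(\tau)d\tau,\qquad Q(t):=\delta^2c(A)+\int_t^AP(\tau)d\tau
\]
are finite and satisfy $cQ<P^2$ and $Q\geq\delta P$. Terms containing $c(A)$ are omitted when $\delta=0$. We put
\[
C_{c,\delta}:=P(-\infty)=\delta c(A)+\int_{-\infty}^Ac(t)dt.
\]
\end{definition}

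For example, $e^t$ is a $\delta$-gain on $(-\infty,0)$ with $C_{c,\delta}=1+\delta$. The gains of \cite[Theorem 6.5]{XZ1} are $0$-gains, and the smooth gains of \cite{XZ2} are $\delta$-gains by \cite[Lemma 4.1]{XZ2}. Non-smooth gains are treated in Remark \ref{Rmk:Nonsmooth}.

\begin{theorem} \label{MainThm:Open}
Assume \textup{(K)} and $(\mathrm H_\delta)$. Let $a<A$, and let $c$ be a $\delta$-gain that is non-decreasing on $(-\infty,a]$. Then for every $f\in\Gamma(\Omega_a,K_\Omega\otimes E)$ with $\int_{\Omega_a}|f|^2c(\psi)e^{-\Phi}<+\infty$, there is an $F\in\Gamma(\Omega,K_\Omega\otimes E)$ such that $F|_{\Omega_a}-f$ is a section of $\calO(K_\Omega\otimes E)\otimes\calI(\Phi)$ and
\begin{equation} \label{Eq:Open}
\int_\Omega|F|^2c(\psi)e^{-\Phi}\leq\frac{C_{c,\delta}}{\int_{-\infty}^ac(t)dt}\int_{\Omega_a}|f|^2c(\psi)e^{-\Phi}.
\end{equation}
\end{theorem}

On weakly pseudoconvex K\"ahler manifolds, the case $\delta=0$, $A=0$, $c=e^t$ gives Theorem \ref{Thm:XZ}, and the case $\delta>0$ gives the main theorem of \cite{XZ2}.

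\medskip

On a Stein manifold, one passes from the openness type to the Ohsawa--Takegoshi type by first extending the section without estimates, and then letting $a\to-\infty$ on relatively compact Stein domains (see \cite[Section 6]{XZ1}). Neither step is available under (K). For instance, $\BB^2\setminus\{0\}$ is complete K\"ahler, but the function $1/z_1$ on its submanifold $\{z_2=0\}$ has no holomorphic extension at all. So the $L^2$ condition has to be used even to show that an extension exists.

Let $f$ be a global section of $\calO(K_\Omega\otimes E)\otimes\calI(\varphi)/\calI(\Phi)$. Choose local holomorphic representatives $f_i$ and a subordinate partition of unity $\rho_i$. The smooth form $\tilde f:=\sum\rho_if_i$ is locally $L^2$ for $e^{-\varphi}$, while $\tilde f-f_i$ and $\db\tilde f$ are locally $L^2$ for $e^{-\Phi}$. We set
\begin{equation} \label{Eq:Norm}
\|f\|_\psi^2:=\sup_{K\Subset\Omega}\ \varliminf_{t\to-\infty}\int_{K\cap\{t<\psi<t+1\}}|\tilde f|^2e^{-\Phi}.
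\end{equation}
Two choices of $\tilde f$ differ by a form that is locally $L^2$ for $e^{-\Phi}$, so they give the same value. Our second main result needs no assumption on the singularities of $\varphi$ and $\psi$.

\begin{theorem} \label{MainThm:OT}
Assume \textup{(K)} and $(\mathrm H_\delta)$, and let $c$ be a $\delta$-gain. Then every section $f$ of $\calO(K_\Omega\otimes E)\otimes\calI(\varphi)/\calI(\Phi)$ with $\|f\|_\psi<+\infty$ is the class of some $F\in\Gamma(\Omega,\calO(K_\Omega\otimes E)\otimes\calI(\varphi))$ such that
\[
\int_\Omega|F|^2c(\psi)e^{-\Phi}\leq C_{c,\delta}\,\|f\|_\psi^2.
\]
\end{theorem}

For extension from non-reduced subspaces under pseudoconvexity assumptions, see Demailly \cite{De16} and Zhou--Zhu \cite{ZZ22}. Singular Hermitian metrics on vector bundles, other than those of the form $he^{-\varphi}$, are studied under such assumptions in \cite{GMY,LXZ}; we do not consider them here.

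To state the classical case, let $S\subset\Omega$ be a closed submanifold of codimension $p$. Suppose that around each point of $S$ there are coordinates $(z',z'')$ in which $S=\{z'=0\}$ and $\psi-p\log|z'|^2$ is bounded. Fix a Hermitian metric $\omega$, and let $dV_\omega[\psi]$ be a positive Radon measure on $S$, for example Ohsawa's measure, such that
\begin{equation} \label{Eq:Measure}
\varlimsup_{t\to-\infty}\int_{\{t<\psi<t+1\}}ge^{-\psi}dV_\omega\leq\int_Sg\,dV_\omega[\psi],\qquad 0\leq g\in C_c^0(\Omega).
\end{equation}

\begin{theorem} \label{MainThm:Sub}
Assume \textup{(K)} and $(\mathrm H_\delta)$, let $c$ be a $\delta$-gain, and let $S$ be as above. Then every $f\in\Gamma(S,(K_\Omega\otimes E)|_S)$ for which the right hand side below is finite has a holomorphic extension $F$ to $\Omega$ with
\[
\int_\Omega|F|^2c(\psi)e^{-\Phi}\leq C_{c,\delta}\int_S|f|^2_{\omega,h}e^{-\varphi}dV_\omega[\psi].
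\]
\end{theorem}

The choice $\psi=\log|z_n|^2$, $c=e^t$ gives the original theorem of \cite{OT}, with the optimal constant and without pseudoconvexity.

\begin{corollary}
Let $\Omega\subset\CC^{n-1}\times\DD$ be a domain carrying a complete K\"ahler metric, let $\varphi$ be psh on $\Omega$, and let $S=\Omega\cap\{z_n=0\}$. Every $f\in\calO(S)$ with $\int_S|f|^2e^{-\varphi}d\lambda<+\infty$ extends to an $F\in\calO(\Omega)$ with
\[
\int_\Omega|F|^2e^{-\varphi}d\lambda\leq\pi\int_S|f|^2e^{-\varphi}d\lambda .
\]
\end{corollary}

We now describe the proofs. We first establish the twisted estimate of Guan--Zhou on complete K\"ahler manifolds, for singular weights and in every degree. Here we combine the Dirichlet problem method of \cite{CWW} with ideas from \cite{De82}. Theorem \ref{MainThm:Open} then follows from a differential inequality, as in \cite{Guan,XZ2}.

For Theorem \ref{MainThm:OT}, we cut $\tilde f$ off at infinity. Completeness makes the resulting error small. However, the twisting factor becomes unbounded as we approach the poles of $\psi$, and a direct estimate multiplies the error by this factor. To avoid this, we regard the pair $(g,\db g)$ as one $\db$-closed $(n+1,1)$-form on the product of $\Omega$ with an elliptic curve, and apply the twisted estimate there. This produces almost holomorphic extensions with the optimal bound. Their errors are small only for the weight $\Phi^{-2}e^{-\Phi}$, and a local argument shows that this suffices to keep the class modulo $\calI(\Phi)$ in the limit.

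Section \ref{Sec:Pre} collects the results that we quote. Section \ref{Sec:Basic} contains the twisted estimate. Theorems \ref{MainThm:Open}, \ref{MainThm:OT} and \ref{MainThm:Sub} are proved in Sections \ref{Sec:Open}, \ref{Sec:OT} and \ref{Sec:Sub}. In Section \ref{Sec:Ex} we show that the constants are optimal, that (K) cannot be replaced by ``K\"ahler'', and that \eqref{Eq:Open} is false without the monotonicity of $c$.

\section{Preliminaries} \label{Sec:Pre}

For a quasi-psh function $u$, the \textbf{multiplier ideal sheaf} $\calI(u)$ consists of the holomorphic germs $g$ with $|g|^2e^{-u}$ locally integrable. It is coherent \cite{Nadel}, so its sections are closed under locally uniform limits \cite{GR}. By the strong openness property \cite{GZsoc}, $\calI(u)=\bigcup_{\sigma>0}\calI((1+\sigma)u)$. If $\psi(x)>-\infty$, then every power of $e^{-\psi}$ is integrable near $x$. Strong openness and H\"older's inequality then give
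\begin{equation} \label{Eq:SameIdeal}
\calI(\Phi)_x=\calI(\varphi)_x\quad\text{whenever }\psi(x)>-\infty.
\end{equation}

For a $\delta$-gain $c$, the weight $c(\psi)e^{-\Phi}$ is locally bounded from below by a positive multiple of $e^{-\varphi}$, hence by a positive constant. Montel's theorem and Fatou's lemma therefore allow us to pass to increasing unions. \emph{So it suffices to prove Theorems \ref{MainThm:Open} and \ref{MainThm:OT} when $\Omega$ carries a complete K\"ahler metric.} We use completeness only in the following form: for every compact set $K$ and every $\eps>0$, there is a smooth compactly supported function $0\leq\theta\leq1$ with $\theta=1$ near $K$ and $|\db\theta|\leq\eps$.

We need the local Ohsawa--Takegoshi theorem.

\begin{theorem}[see \cite{OT,De00}] \label{Thm:LocalOT}
Let $B=\{|z'|<r\}\times B''\subset\CC^p\times\CC^{n-p}$, where $B''$ is a ball, and let $u$ be psh on $B$. Every $f\in\calO(B'')$ that is $L^2$ for $e^{-u(0,\cdot)}$ has an extension $F\in\calO(B)$ with
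\[
\int_B\frac{|F|^2e^{-u}}{|z'|^{2p}\log^2(er/|z'|)}d\lambda\leq C_p\int_{B''}|f|^2e^{-u(0,\cdot)}d\lambda,
\]
where $C_p$ depends only on $p$. In particular, every germ of $\calI(u|_{\{z'=0\}})$ is the restriction of a germ of $\calI(u)$.
\end{theorem}

Next we recall Demailly's regularization by convolution along the exponential map. The estimates are local, so they hold on relatively compact sets. It matters for us that the operators are linear.

\begin{theorem}[{see \cite[\S\S8--9]{De82} and \cite[\S\S3--4]{De94}}] \label{Thm:Reg}
Let $(M,\omega)$ be a K\"ahler manifold and $D\Subset M$. For small $r>0$ there are linear operators $R_r$, from $L^1_\loc(M)$ to smooth functions near $\overline D$, with the following properties. If $u$ is quasi-psh and $\ddbar u\geq\gamma$ with $\gamma$ continuous, then on $\overline D$:

(1) for every large constant $K$, $R_ru+Kr^2$ decreases to $u$ as $r\searrow0$;

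(2) $\ddbar R_ru\geq\gamma-\varrho_r\omega$, where the functions $\varrho_r\geq0$ are continuous, uniformly bounded, and tend to $0$ almost everywhere.
\end{theorem}

\begin{lemma}[{see \cite[Lemma 4.1]{GZ}}] \label{Lemma:Twist}
Let $(E,h)$ be a Hermitian holomorphic vector bundle on a K\"ahler manifold $(M,\omega)$ of dimension $m$, and let $\eta,\lambda>0$ be smooth functions. Put
\[
\Theta:=\eta\sqrt{-1}\Theta(E,h)-\big(\ddbar\eta+\lambda^{-1}\sqrt{-1}\partial\eta\wedge\db\eta\big)\otimes\Id_E .
\]
Then every smooth compactly supported $E$-valued $(m,q)$-form $\alpha$ satisfies
\[
\int_M(\eta+\lambda)|\db^*\alpha|^2+\int_M\eta|\db\alpha|^2\geq\int_M\inner{[\Theta,\Lambda_\omega]\alpha,\alpha}.
\]
\end{lemma}

On $(m,q)$-forms one has $[\Theta,\Lambda_\omega]\geq0$ if $\Theta\geq_\Nak0$, and $[\omega,\Lambda_\omega]=q$. Moreover, $[\sqrt{-1}\xi\wedge\bar\xi,\Lambda_\omega]=(\bar\xi\wedge)(\bar\xi\wedge)^*$ for every $(1,0)$-form $\xi$.

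\begin{lemma} \label{Lemma:Weak}
Suppose that $u_j\rightharpoonup u$ in $L^2_\loc$, that the weights $W_j\geq0$ converge almost everywhere to a finite function $W$, and that $\int|u_j|^2W_j$ is bounded. Then $\sqrt{W_j}\,u_j\rightharpoonup\sqrt W\,u$ in $L^2$, and $\int|u|^2W\leq\varliminf\int|u_j|^2W_j$.
\end{lemma}

\begin{proof}
Any weak limit point of $\sqrt{W_j}\,u_j$ equals $\sqrt W\,u$ on each compact set where $W$ is bounded and $W_j\to W$ uniformly. By Egorov's theorem, countably many such sets cover the manifold up to a null set.
\end{proof}

\section{An $L^2$ Existence Theorem on Complete K\"ahler Manifolds} \label{Sec:Basic}

Given $b<a<A$, a \textbf{cut-off pair} for $(b,a)$ is a pair $(v,\chi)$, where $v$ is a smooth convex function on $\RR$ and $\chi=1-v'$, such that
\[
\supp v''\subset(b,a),\qquad v'=0\text{ on }(-\infty,b],\qquad v(t)=t\text{ on }[a,+\infty).
\]
Then $0\leq\chi\leq1$ and $\max\{t,b\}\leq v(t)\leq\max\{t,a\}$. For any $\sigma>0$, we can arrange that $v''\leq(1+\sigma)/(a-b)$.

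\begin{proposition} \label{Prop:Basic}
Let $(M,\omega)$ be a complete K\"ahler manifold of dimension $m$, on which $(E,h)$, $\varphi$ and $\psi<A$ satisfy $(\mathrm H_\delta)$. Let $c$ be a $\delta$-gain and $(v,\chi)$ a cut-off pair for $(b,a)$. Let $f$ be a smooth $\db$-closed $E$-valued $(m,q)$-form on $M_a=\{\psi<a\}$, where $0\leq q<m$. Assume that $\int_{K\cap M_a}|f|^2e^{-\varphi}<+\infty$ for every $K\Subset M$, and that
\[
N:=P(b)\int_{M_a}v''(\psi)|f|^2e^{-\Phi}<+\infty .
\]
Then there is an $E$-valued $(m,q)$-form $u$ on $M$ with $L^2_\loc$ coefficients such that
\[
\db\big(\chi(\psi)f-u\big)=0\quad\text{and}\quad\int_M|u|^2c(v(\psi))e^{-\Phi}\leq N.
\]
\end{proposition}

\begin{proof}
\step1 \emph{An a priori inequality.} Put $k=-\log P$, $s=Q/P$ and $g=P/c-s$. The definition of a gain gives $g>0$ and $s\geq\delta$. Since $k'=c/P$ and $s'=cQ/P^2-1$, we have
\begin{equation} \label{Eq:ODE}
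s'=-gk'<0,\qquad sk'-s'=1,\qquad sk''-s''=-s'k'=(s')^2/g .
\end{equation}

Fix an open set $D\Subset M$. For large $\nu$, let
\[
\varphi_\nu=R_{1/\nu}\varphi+K\nu^{-2},\qquad\psi_\nu=R_{1/\nu}\psi+K\nu^{-2},\qquad\Phi_\nu=\varphi_\nu+\psi_\nu,
\]
so that $\varphi_\nu\searrow\varphi$ and $\psi_\nu\searrow\psi$ on $\overline D$. By compactness, after discarding finitely many $\nu$, the values of $y_\nu:=v(\psi_\nu)$ on $\overline D$ lie in a fixed compact subset of $[b,A)$. Define
\[
\eta=s(y_\nu),\quad\lambda=g(y_\nu),\quad W_\nu=P(y_\nu)e^{-\Phi_\nu},\quad W=P(v(\psi))e^{-\Phi}.
\]
Then $W_\nu\to W$ almost everywhere, and $C^{-1}\leq W_\nu\leq CW$ on $D$ with $C$ independent of $\nu$. Moreover $\eta\leq s(b)$, and this bound is independent of $D$ as well.

Set $\delta'=\delta$ if $\delta>0$. If $\delta=0$, let $\delta'>0$ be a lower bound for $\eta$ on $D$ that is independent of $\nu$. In both cases $(\mathrm H_{\delta'})$ holds and $\eta\geq\delta'$.

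We apply Lemma \ref{Lemma:Twist} to the metric $hW_\nu$. By \eqref{Eq:ODE}, and omitting $\Id_E$,
\begin{align*}
\Theta={}&\eta\Big(\sqrt{-1}\Theta(E,h)+\ddbar\Phi_\nu+\frac{v'(\psi_\nu)}{\eta}\ddbar\psi_\nu\Big)\\
&+v''(\psi_\nu)\sqrt{-1}\partial\psi_\nu\wedge\db\psi_\nu .
\end{align*}
Since $0\leq v'/\eta\leq1/\delta'$, the bracket is at each point a convex combination of the curvatures of $he^{-\Phi_\nu}$ and $he^{-\Phi_\nu-\psi_\nu/\delta'}$. By linearity, $\Phi_\nu$ and $\Phi_\nu+\psi_\nu/\delta'$ are, up to constants, the regularizations of $\Phi$ and $\Phi+\psi/\delta'$. So Theorem \ref{Thm:Reg} provides smooth functions $\ell_\nu\geq1/\nu$ on $D$, uniformly bounded and tending to $0$ almost everywhere, such that
\begin{equation} \label{Eq:Apriori}
\begin{aligned}
\mathcal E_\nu(\alpha)&:=\int_D\big((\eta+\lambda)|\db^*\alpha|^2+\eta|\db\alpha|^2+\ell_\nu|\alpha|^2\big)W_\nu\\
&\geq\int_Dv''(\psi_\nu)\,|(\db\psi_\nu\wedge)^*\alpha|^2W_\nu
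\end{aligned}
\end{equation}
for all test forms $\alpha$ of type $(m,q+1)$ on $D$. Here $\db^*$ is the formal adjoint for $hW_\nu$. We write $\|\cdot\|_\nu$ and $(\cdot,\cdot)_\nu$ for the corresponding norm and inner product.

\medskip
\step2 \emph{A Dirichlet problem.} Since $\psi_\nu$ is continuous and $\psi_\nu\geq\psi$, the support of $\chi(\psi_\nu)$ in $D$ lies in $M_a$. Hence
\[
\xi_\nu:=\db(\chi(\psi_\nu)f)=-v''(\psi_\nu)\,\db\psi_\nu\wedge f
\]
is a smooth $\db$-closed form on $D$. By \eqref{Eq:Apriori} and the Cauchy--Schwarz inequality,
\[
|(\xi_\nu,\alpha)_\nu|^2\leq N_\nu\,\mathcal E_\nu(\alpha),\qquad N_\nu:=\int_Dv''(\psi_\nu)|f|^2W_\nu .
\]
Where $v''(\psi_\nu)\neq0$, we have $\psi<a$ and $e^{-\Phi_\nu}\leq e^{-b-\varphi}$. Dominated convergence therefore gives $\lim N_\nu\leq N$.

The completion of the test forms for $\mathcal E_\nu$ embeds in $L^2(D)$. By the Riesz theorem, it contains an element $\alpha_\nu$ with $\mathcal E_\nu(\alpha_\nu)\leq N_\nu$ and
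\[
\db\big((\eta+\lambda)\db^*\alpha_\nu\big)+\db^*(\eta\,\db\alpha_\nu)+\ell_\nu\alpha_\nu=\xi_\nu .
\]
This system is elliptic, so $\alpha_\nu$ is smooth in $D$. Put
\[
u_\nu:=(\eta+\lambda)\db^*\alpha_\nu,\qquad
\beta_\nu:=\db\big(\chi(\psi_\nu)f-u_\nu\big)=\db^*(\eta\,\db\alpha_\nu)+\ell_\nu\alpha_\nu .
\]
Since $\eta+\lambda=(P/c)(y_\nu)$, we have
\begin{equation} \label{Eq:unu}
\int_D|u_\nu|^2c(y_\nu)e^{-\Phi_\nu}\leq N_\nu .
\end{equation}

\medskip
\step3 \emph{The error term.} Let $0\leq\theta\leq1$ be a test function on $D$ with $|\db\theta|\leq\eps$, and let $\zeta$ be a $\db$-closed $L^2_\loc$ form of type $(m,q+1)$ on $D$. Then
\[
(\beta_\nu,\theta^2\zeta)_\nu=(\eta\,\db\alpha_\nu,2\theta\,\db\theta\wedge\zeta)_\nu+(\ell_\nu\alpha_\nu,\theta^2\zeta)_\nu,
\]
and hence
\begin{equation} \label{Eq:Cacc}
|(\theta\beta_\nu,\theta\zeta)_\nu|\leq\sqrt{N_\nu}\Big(2\eps\sqrt{s(b)}\,\|\theta\zeta\|_\nu+\|\sqrt{\ell_\nu}\,\theta\zeta\|_\nu\Big).
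\end{equation}
The choice $\zeta=\beta_\nu$ shows that $\|\theta\beta_\nu\|_\nu$ is bounded for each $\theta$. Together with \eqref{Eq:unu}, this lets us assume that $u_\nu\rightharpoonup u_D$ and $\beta_\nu\rightharpoonup\beta_D$ in $L^2_\loc(D)$. Also $\chi(\psi_\nu)f\to\chi(\psi)f$ in $L^2(D)$. By Lemma \ref{Lemma:Weak},
\begin{equation} \label{Eq:uD}
\db\big(\chi(\psi)f-u_D\big)=\beta_D,\qquad\int_D|u_D|^2c(v(\psi))e^{-\Phi}\leq N,
\end{equation}
and $\sqrt{W_\nu}\,\theta\beta_\nu\rightharpoonup\sqrt W\,\theta\beta_D$ in $L^2$.

Now take $\zeta=\beta_D$ in \eqref{Eq:Cacc}. Since $W_\nu\leq CW$, dominated convergence shows that $\sqrt{W_\nu}\,\theta\beta_D\to\sqrt W\,\theta\beta_D$ strongly and that $\|\sqrt{\ell_\nu}\,\theta\beta_D\|_\nu\to0$. In the limit we obtain
\begin{equation} \label{Eq:betaD}
\int_D\theta^2|\beta_D|^2W\leq4\eps^2s(b)N .
\end{equation}

\medskip
\step4 \emph{Exhaustion.} Choose test functions $\theta_j$ on $M$ with $|\db\theta_j|\leq1/j$ that equal $1$ on an exhausting sequence of compact sets, and choose $D_j\Subset M$ containing $\supp\theta_j$. The weights in \eqref{Eq:uD} and \eqref{Eq:betaD} do not depend on $j$, and they are locally bounded from below by positive constants. Hence $\beta_{D_j}\to0$ in $L^2_\loc(M)$, and a subsequence of $u_{D_j}$ converges weakly in $L^2_\loc(M)$. Its limit $u$ has the required properties.
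\end{proof}

\begin{remark}
The functions in \eqref{Eq:ODE} are those of \cite{GZ}. Solving a twisted Laplace equation on $D$ and controlling the error by cut-off functions is the method of \cite[Section 3]{CWW}. There $M\subset\CC^n$, so regularization causes no loss of positivity. Our treatment of a loss that tends to $0$ only almost everywhere is modelled on \cite[\S5]{De82}.
\end{remark}

\section{Optimal $L^2$ Extensions of Openness Type} \label{Sec:Open}

With Proposition \ref{Prop:Basic} in hand, we use the differential inequality for minimal $L^2$ integrals. It originates in \cite{Guan}, and the form needed here is that of \cite[Theorem 2.2]{XZ2}. We include the short argument.

\begin{proof}[The proof of Theorem \ref{MainThm:Open}]
We may assume that $\Omega$ is complete K\"ahler. Let $\|\cdot\|_U$ be the $L^2$ norm on $U$ for the weight $c(\psi)e^{-\Phi}$. For $t\leq a$, let $F_t$ be the holomorphic section of least norm on $\Omega_t$ that agrees with $f$ modulo $\calI(\Phi)$, and put $I(t)=\|F_t\|^2_{\Omega_t}$. The function $I$ is non-decreasing. Let $I_*\in[0,+\infty]$ be the infimum of $\|F\|^2_\Omega$ over the global holomorphic sections that agree with $f$ modulo $\calI(\Phi)$ on $\Omega_a$. It is attained if it is finite.

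Let $b<t\leq a$ and $\Delta=I(t)-I(b)$. Then $\|F_t\|^2_{\Omega_t\setminus\Omega_b}\leq\Delta$. Take a cut-off pair for $(b,t)$ with $v''\leq(1+\sigma)/(t-b)$. The monotonicity of $c$ gives $c(v(\psi))\geq c(\psi)$. So Proposition \ref{Prop:Basic} with $q=0$ yields a holomorphic section $F=\chi(\psi)F_t-u$ on $\Omega$ with
\[
\|u\|_\Omega^2\leq\int_\Omega|u|^2c(v(\psi))e^{-\Phi}\leq\frac{(1+\sigma)P(b)}{c(b)}\,\frac{\Delta}{t-b}.
\]
On $\Omega_t$, both $u$ and $(1-\chi(\psi))F_t$ are locally $L^2$ for $e^{-\Phi}$. Hence $F$ agrees with $f$ modulo $\calI(\Phi)$ on $\Omega_t$. Since $F$ and $f$ are locally $L^2$ for $e^{-\varphi}$, \eqref{Eq:SameIdeal} gives the same on all of $\Omega_a$.

By minimality, $F-F_t$ is orthogonal to $F_t$ on $\Omega_t$. Therefore
\[
I_*-I(t)\leq\|F\|_\Omega^2-I(t)=\|F-\mathbf 1_{\Omega_t}F_t\|^2_\Omega\leq\big(\|u\|_\Omega+\sqrt\Delta\big)^2 .
\]
In particular, $I_*<+\infty$. Letting $\sigma\to0$ and then $b\to t$, we find
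\begin{equation} \label{Eq:Diff}
I_*-I(t)\leq\frac{P(t)}{c(t)}I'(t)\quad\text{for almost every }t<a .
\end{equation}

If $I_*\leq I(a)$, we are done. Otherwise $G=I_*-I$ is positive and non-increasing on $(-\infty,a]$, and \eqref{Eq:Diff} says that $(\log G)'\leq(\log P)'$ almost everywhere. The increment of a non-increasing function is at most the integral of its derivative. Hence $G(a)\leq G(t)P(a)/P(t)\leq I_*P(a)/P(t)$ for $t<a$. Letting $t\to-\infty$ gives
\[
I_*\,\big(C_{c,\delta}-P(a)\big)\leq C_{c,\delta}\,I(a)\leq C_{c,\delta}\|f\|_{\Omega_a}^2,
\]
which is \eqref{Eq:Open}.
\end{proof}

\begin{remark} \label{Rmk:Nonsmooth}
Let $A<+\infty$, and let $c>0$ be bounded, integrable and non-decreasing, with $\varliminf_{t\to-\infty}c(t)e^{-t}>0$. If $c$ is smooth, it is a $\delta$-gain for every $\delta$. Indeed, $P^2/c-Q$ has derivative $-P-c'P^2/c^2<0$ and tends to $0$ at $A$, and then $Q/P$ decreases to $\delta$.

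If $c$ is not smooth, extend it by $c(A)$ and average it smoothly over $(t,t+1/j)$. This gives $\delta$-gains $c_j\geq c$ with $P_j\to P$ uniformly. Applying Proposition \ref{Prop:Basic} to $c_j$ in the proof above, and letting $j\to+\infty$ before $b\to t$, we again obtain \eqref{Eq:Diff}. So Theorem \ref{MainThm:Open} holds for $c$, and it covers all the gains of \cite{XZ2}. Theorems \ref{MainThm:OT} and \ref{MainThm:Sub} pass from $c_j$ to $c$ by Montel's theorem.
\end{remark}

\section{Optimal $L^2$ Extensions of Ohsawa--Takegoshi Type} \label{Sec:OT}

\subsection{The Product with an Elliptic Curve} \hfill

The next estimate applies to forms that need not be holomorphic. Its point is that $U$ and $V$ carry the same weight, and that the twisting factor does not appear.

\begin{proposition} \label{Prop:Graph}
Let $(\Omega,\omega)$ be complete K\"ahler and assume $(\mathrm H_\delta)$. Let $c$ be a $\delta$-gain, $(v,\chi)$ a cut-off pair, and $\eps>0$. Let $g$ be a smooth compactly supported $E$-valued $(n,0)$-form such that $g$ and $\db g$ are $L^2$ for $e^{-\varphi}$. Then there are $L^2_\loc$ forms $U$ and $V$, of types $(n,0)$ and $(n,1)$, such that
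\[
\db\big(\chi(\psi)g-U\big)=\chi(\psi)\db g-V
\]
and
\[
\int_\Omega\Big(|U|^2+\frac{|V|^2}{\eps^2}\Big)c(v(\psi))e^{-\Phi}\leq C_{c,\delta}\int_\Omega v''(\psi)\Big(|g|^2+\frac{|\db g|^2}{\eps^2}\Big)e^{-\Phi}.
\]
\end{proposition}

\begin{proof}
Let $T=\CC/(\ZZ+\sqrt{-1}\ZZ)$, with coordinate $w$ and Lebesgue measure $d\lambda$. The function $\mathbf e(w)=\exp(\pi\sqrt{-1}(w+\bar w))$ on $T$ has modulus $1$, and $\db\mathbf e=\mathbf e\,\tau$ with $\tau=\pi\sqrt{-1}\,d\bar w$. We scale the flat metric of $T$ so that $|\tau|=\eps$. The product $M=\Omega\times T$ is complete K\"ahler, and the pull-backs of $(E,h)$, $\varphi$ and $\psi$ satisfy $(\mathrm H_\delta)$.

Every $E$-valued $(n+1,1)$-form on $M$ can be written uniquely as
\[
Z=(Z_1+\tau\wedge Z_0)\wedge dw,
\]
where $Z_i$ is an $(n,i)$-form on $\Omega$ depending on $w$. Up to a constant factor, $|Z|^2dV_M$ equals $(|Z_0|^2+\eps^{-2}|Z_1|^2)\,dV_\omega\,d\lambda$. For $Z\in L^2_\loc$, define the Fourier coefficients
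\[
\widehat Z_i:=\int_TZ_i\,\overline{\mathbf e}\,d\lambda .
\]
They satisfy $|\widehat Z_i|^2\leq\int_T|Z_i|^2d\lambda$. If $\db Z=0$, the terms containing $d\bar w$ give $\partial Z_1/\partial\bar w=\pi\sqrt{-1}\,\db_\Omega Z_0$ in the sense of distributions. Integrating against $\overline{\mathbf e}$, we obtain
\begin{equation} \label{Eq:Fourier}
\widehat Z_1=\db\widehat Z_0\quad\text{on }\Omega .
\end{equation}

Now apply Proposition \ref{Prop:Basic} on $M$, with $q=1$, to the closed form
\[
f:=\db(\mathbf e\,g\wedge dw)=(\mathbf e\,\db g+\tau\wedge\mathbf e\,g)\wedge dw .
\]
Let $u$ be the resulting form, and put $U=\widehat u_0$ and $V=\widehat u_1$. The required equation is \eqref{Eq:Fourier} for $Z=\chi(\psi)f-u$. The required estimate follows from the one for $u$, since $P\leq C_{c,\delta}$.
\end{proof}

\subsection{A Closedness Property of Multiplier Ideal Sheaves} \hfill

A gain is integrable, so as the cut-off moves to $-\infty$ we lose control of $V$ for the weight $e^{-\Phi}$. The following lemma shows that a weaker control is enough.

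\begin{lemma} \label{Lemma:Closed}
Let $\Phi\leq-1$ be a psh function on a domain $B\subset\CC^n$, with $\Phi\not\equiv-\infty$. Let $G_j\rightharpoonup G$ in $L^2(B)$. Assume that
\[
\int_B\big(|G_j|^2+|\db G_j|^2\big)e^{-\Phi}<+\infty\ \text{ for each }j,\qquad\int_B|\db G_j|^2\frac{e^{-\Phi}}{\Phi^2}\to0 .
\]
Then $G\in\Gamma(B,\calI(\Phi))$.
\end{lemma}

\begin{proof}
Since $\Phi^{-2}e^{-\Phi}\geq1$, the limit $G$ is holomorphic. Passing to convex combinations of tails (Mazur's lemma) and then to a subsequence, we may assume that
\begin{equation} \label{Eq:Summable}
\sum_j\int_B\big(|G_j-G|^2+|\db G_j|^2\Phi^{-2}e^{-\Phi}\big)<+\infty .
\end{equation}
The set $Z=\{x:G_x\notin\calI(\Phi)_x\}$ is the zero set of the coherent ideal $(\calI(\Phi):G)$. It lies in $\{\Phi=-\infty\}$, so it is a proper analytic subset. We must show that it is empty.

\medskip
\step1 \emph{$Z$ has no isolated point.} Suppose that $0$ is one. By the Nullstellensatz, there is a $k\geq1$ such that $z_i^kG\in\calI(\Phi)_0$ for all $i$. By strong openness, there are $\sigma\in(0,1)$ and a ball $B_0\Subset B$, centered at $0$ and of radius less than $1/e$, such that
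\[
\int_{B_0}|z|^{2k}|G|^2e^{-(1+\sigma)\Phi}<+\infty .
\]
Put $\Psi=\max\{\Phi,\frac k\sigma\log|z|^2\}$ on $B_0$. On the set $\{\Phi<\Psi\}$ we have $e^{\sigma\Phi}\leq|z|^{2k}$, so $|G|^2e^{-\Phi}$ is integrable there. Thus we reach a contradiction if we show that $G\in\calI(\Psi)_0$.

We have $1\leq-\Psi\leq-\Phi$, and $e^x/x^2\leq2e^y/y^2$ for $1\leq x\leq y$. Since $|z|\Psi^2$ is bounded, it follows that
\[
|z|e^{-\Psi}\leq C\,\Psi^{-2}e^{-\Psi}\leq2C\,\Phi^{-2}e^{-\Phi}\quad\text{on }B_0 .
\]
Each $\db G_j$ is $L^2$ for $e^{-\Psi}$. So we can choose $\kappa_j\in(0,1)$ such that the functions $\rho_j=(|z|^2+\kappa_j^2)^{1/2}$ satisfy $\int_{B_0}\rho_j|\db G_j|^2e^{-\Psi}\to0$. These functions are uniformly bounded, and
\[
\ddbar\rho_j\geq\frac{1}{4\rho_j}\ddbar|z|^2 .
\]
H\"ormander's estimate for the weight $\Psi+\rho_j$ (see \cite{De82}) gives functions $y_j$ on $B_0$ with $\db y_j=\db G_j$ and
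\[
\int_{B_0}|y_j|^2e^{-\Psi}\leq C'\int_{B_0}\rho_j|\db G_j|^2e^{-\Psi}\to0 .
\]
The holomorphic functions $G_j-y_j$ are sections of $\calI(\Psi)$, and they converge to $G$ in $L^2(B_0)$. Hence $G\in\calI(\Psi)_0$.

\medskip
\step2 \emph{Induction on $n$.} For $n=1$, the set $Z$ is discrete, so it is empty by Step 1. Let $n\geq2$. The statement is local, so we may take $B$ to be a polydisc. Fix an index $i$ and put $H_\zeta=B\cap\{z_i=\zeta\}$.

By Fubini's theorem and \eqref{Eq:Summable}, for almost every $\zeta$ the restrictions of $\Phi$, $G_j$ and $G$ to $H_\zeta$ satisfy the hypotheses of the lemma. Here we use that tangential weak derivatives in $L^2$ commute with restriction to almost every slice. For such $\zeta$ and any $x\in H_\zeta$, the induction hypothesis and Theorem \ref{Thm:LocalOT} give
\begin{equation} \label{Eq:Slice}
G=g+(z_i-\zeta)g'\quad\text{with }g\in\calI(\Phi)_x,\ g'\in\calO_x .
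\end{equation}

Let $\calJ=\calI(\Phi)+\calO\cdot G$. The kernels of multiplication by $z_i-\zeta$ on $\calO/\calJ$ are coherent subsheaves with pairwise disjoint supports. By the Noether property of coherent sheaves \cite{GR}, only finitely many of them are non-zero on a given compact set. So we may also assume that $z_i-\zeta$ acts injectively on $\calO/\calJ$.

Then \eqref{Eq:Slice} forces $g'\in\calJ_x$, say $g'\equiv g''G$ modulo $\calI(\Phi)_x$. It follows that $(1-(z_i-\zeta)g'')G\in\calI(\Phi)_x$. The first factor is a unit, so $x\notin Z$.

We have shown that $z_i(Z)$ has measure zero. By the open mapping theorem, $z_i$ is constant on each irreducible component of $Z$. As $i$ was arbitrary, $Z$ is discrete. By Step 1 it is empty.
\end{proof}

\subsection{The Proof of Theorem \ref{MainThm:OT}} \hfill

\begin{proof}
We may assume that $(\Omega,\omega)$ is complete K\"ahler.

\medskip
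\step1 \emph{We may assume that $\varliminf_{t\to-\infty}t^2c(t)>0$.} Near $-\infty$ the function $c$ is monotone and integrable, so $|t|c(t)\to0$. Also $Q=O(|t|)$ and $P\to C_{c,\delta}>0$. Choose $t_0<A$ with $cQ\leq P^2/2$ on $(-\infty,t_0]$. Let $\kappa\geq0$ be a smooth function, supported in $(-\infty,t_0]$ and equal to $t^{-2}$ near $-\infty$. Put $c_\sigma=c+\sigma\kappa$.

The associated functions $P_\sigma,Q_\sigma$ agree with $P,Q$ on $[t_0,A)$. On $(-\infty,t_0]$ we have $P_\sigma\geq P\geq P(t_0)>0$, and $c_\sigma Q_\sigma\leq cQ+O(\sigma)$ uniformly. Hence $c_\sigma Q_\sigma<P_\sigma^2$ for small $\sigma>0$. Then $Q_\sigma/P_\sigma$ is decreasing, so it is still at least $\delta$. Thus $c_\sigma\geq c$ is a $\delta$-gain, and $C_{c_\sigma,\delta}\to C_{c,\delta}$ as $\sigma\to0$. By Montel's theorem, the result for the gains $c_\sigma$ implies the result for $c$.

\medskip
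\step2 \emph{Almost holomorphic extensions.} Choose test functions $0\leq\theta_j\leq1$ with $|\db\theta_j|\leq j^{-2}$ that equal $1$ on an exhausting sequence of compact sets. Put $K_j=\supp\theta_j$. By \eqref{Eq:Norm}, and because $|\db\tilde f|^2e^{-\Phi}$ is locally integrable, there are $t_j<\min\{-j,A-1\}$ with
\[
\int_{K_j\cap\{t_j<\psi<t_j+1\}}|\tilde f|^2e^{-\Phi}\leq\|f\|_\psi^2+\frac1j,\qquad
\int_{K_j\cap\{\psi<t_j+1\}}|\db\tilde f|^2e^{-\Phi}\leq\frac1{j^4}.
\]
Let $(v_j,\chi_j)$ be a cut-off pair for $(t_j,t_j+1)$ with $v_j''\leq1+1/j$. We apply Proposition \ref{Prop:Graph} with $g=\theta_j\tilde f$ and $\eps=1/j$. Since
\[
j^2|\db g|^2\leq2j^{-2}|\tilde f|^2+2j^2|\db\tilde f|^2,
\]
the resulting forms $U_j,V_j$ satisfy
\begin{equation} \label{Eq:UV}
\varlimsup_{j\to+\infty}\int_\Omega\big(|U_j|^2+j^2|V_j|^2\big)w_j\leq C_{c,\delta}\|f\|_\psi^2,\qquad w_j:=c(v_j(\psi))e^{-\Phi}.
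\end{equation}

Fix a compact set $K$. There is an $a_K<A$ such that $\psi\leq v_j(\psi)\leq a_K$ on $K$ for all $j$. On $(-\infty,a_K]$, the gain dominates positive multiples of $e^t$ and of $(1+t^2)^{-1}$. Moreover $\psi\geq\Phi-\sup_K\varphi$ on $K$. So there is a constant $\kappa_K>0$, independent of $j$, with
\begin{equation} \label{Eq:Lower}
w_j\geq\kappa_K\quad\text{and}\quad w_j\geq\kappa_K\frac{e^{-\Phi}}{1+\Phi^2}\qquad\text{on }K .
\end{equation}

Put $F_j=\chi_j(\psi)\theta_j\tilde f-U_j$. The first term tends to $0$ in $L^2_\loc$. After passing to a subsequence, $F_j$ and $-U_j$ therefore converge weakly in $L^2_\loc$ to the same form $F$. Since $w_j\to c(\psi)e^{-\Phi}$ almost everywhere, Lemma \ref{Lemma:Weak} and \eqref{Eq:UV} give
\[
\int_\Omega|F|^2c(\psi)e^{-\Phi}\leq C_{c,\delta}\|f\|^2_\psi .
\]

\medskip
\step3 \emph{$F$ is holomorphic and represents $f$.} Let $B$ be a small coordinate ball, relatively compact in the domain of a representative $f_i$. We may assume that $E$ is trivial near $\overline B$, and that $\Phi$ differs on $B$ by a bounded function from a psh function $\Phi_0\leq-1$. For large $j$ we have $\theta_j=1$ on $B$, and there
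\begin{gather*}
G_j:=F_j-f_i=\chi_j(\psi)(\tilde f-f_i)-(1-\chi_j(\psi))f_i-U_j,\\
\db G_j=\chi_j(\psi)\db\tilde f-V_j .
\end{gather*}
For fixed $j$, every term on the right is $L^2$ on $B$ for $e^{-\Phi}$. Indeed, $1-\chi_j(\psi)$ vanishes where $\psi\leq t_j$, and $c(v_j(\psi))$ has a positive lower bound on $B$. By the choice of $t_j$, \eqref{Eq:UV} and \eqref{Eq:Lower},
\[
\int_B|\db G_j|^2\,\Phi_0^{-2}e^{-\Phi_0}=O(j^{-2}).
\]
We apply Lemma \ref{Lemma:Closed} to each component of $G_j$. It shows that $F-f_i$ is a holomorphic section of $\calO(K_\Omega\otimes E)\otimes\calI(\Phi)$ on $B$.
\end{proof}

\section{Application: Extension from Submanifolds} \label{Sec:Sub}

To deduce Theorem \ref{MainThm:Sub}, we need local extensions that behave well for the singular weight $e^{-\varphi}$. The next lemma and Step 2 below amount to a form of the generalized Siu lemma of Zhou--Zhu \cite{ZZ17}. We prove the version that we use. For a function $g\geq0$ near $0\in\CC^p\times\CC^{n-p}$ and a fixed small $\rho>0$, put
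\[
M_r(g):=r^{-2p}\int_{\{|z'|<r,\ |z''|<\rho\}}g\,d\lambda .
\]

\begin{lemma} \label{Lemma:Good}
Let $\varphi<0$ be psh near $0$. Let $f(z'')$ be holomorphic, with $|f|^2e^{-\varphi(0,\cdot)}$ integrable near $0$. Then there are $\rho,\kappa>0$ and a bounded holomorphic extension $F$ of $f$ to $\{|z'|<\rho/4,\ |z''|<\rho\}$ such that
\begin{equation} \label{Eq:Good}
\sup_{0<r\leq\rho/4}M_r\big(|F|^2e^{-(1+\kappa)\varphi}\big)<+\infty .
\end{equation}
\end{lemma}

\begin{proof}
If $f=0$, take $F=0$. Otherwise, by strong openness, we can choose $\rho$ and $\kappa$ so that $|f|^2e^{-(1+2\kappa)\varphi(0,\cdot)}$ is integrable on $\{|z''|<2\rho\}$. Put $r_j=2^{-j}\rho$. Let $F_j$ be the extension to $\{|z'|<r_j,\ |z''|<2\rho\}$ given by Theorem \ref{Thm:LocalOT} for the weight $(1+2\kappa)\varphi$. The function $x^{2p}\log^2(er_j/x)$ increases on $(0,r_j]$, so
\[
M_{r_k}\big(|F_j|^2e^{-(1+2\kappa)\varphi}\big)\leq C(1+k-j)^2,\qquad k\geq j .
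\]
Here and below, $C$ is independent of $j$ and $k$. The mean value inequality gives $|F_j|\leq C$ on $\{|z'|\leq r_{j+1},\ |z''|\leq\rho\}$.

The difference $D_j=F_j-F_{j+1}$ vanishes on $\{z'=0\}$. For $k\geq j+2$, the Schwarz lemma gives $|D_j|\leq C2^{j-k}$ on $\{|z'|<r_k,\ |z''|<\rho\}$. By H\"older's inequality,
\begin{align*}
M_{r_k}\big(|D_j|^2e^{-(1+\kappa)\varphi}\big)
&\leq M_{r_k}\big(|D_j|^2e^{-(1+2\kappa)\varphi}\big)^{\frac{1+\kappa}{1+2\kappa}}M_{r_k}\big(|D_j|^2\big)^{\frac{\kappa}{1+2\kappa}}\\
&\leq C(1+k-j)^2\,4^{-\frac{\kappa(k-j)}{1+2\kappa}} .
\end{align*}
Since $F_0=F_{k-1}+\sum_{j=0}^{k-2}D_j$, Minkowski's inequality bounds $M_{r_k}(|F_0|^2e^{-(1+\kappa)\varphi})$ independently of $k\geq2$. So $F=F_0$ satisfies \eqref{Eq:Good}.
\end{proof}

\begin{proof}[The proof of Theorem \ref{MainThm:Sub}]
\step1 \emph{A section of the quotient sheaf.} Averaging the left hand side of \eqref{Eq:Measure} in $t$ shows that $dV_\omega[\psi]$ locally dominates a positive multiple of the Lebesgue measure of $S$. So $|f|^2e^{-\varphi}$ is locally integrable on $S$. Locally, $\varphi$ differs from a negative psh function by a smooth function, and Lemma \ref{Lemma:Good} applies to the components of $f$. We obtain charts $U_i$ covering $S$ and bounded extensions $f_i$ on $U_i$ that satisfy \eqref{Eq:Good}. We take $f_i=0$ if $f$ vanishes identically on $S\cap U_i$. We add $U_0=\Omega\setminus S$ and $f_0=0$.

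Each $f_i$ is a section of $\calO(K_\Omega\otimes E)\otimes\calI(\varphi)$. We claim that $G=f_i-f_l$ is locally $L^2$ for $e^{-\Phi}$. Away from $S$ this is clear, since $\psi$ is locally bounded on $U_i\setminus S$ for $i\neq0$. Near a point of $S$, we have $G=O(|z'|)$, and $G$ satisfies \eqref{Eq:Good} for some $\kappa>0$. H\"older's inequality gives
\[
M_r(|G|^2e^{-\varphi})\leq C\,M_r(|G|^2)^{\frac\kappa{1+\kappa}}\leq C'r^{\frac{2\kappa}{1+\kappa}} .
\]
Summing over dyadic $r$, we see that $|G|^2e^{-\varphi}|z'|^{-2p}$ is integrable, as claimed. So the $f_i$ define a section $[f]$ of $\calO(K_\Omega\otimes E)\otimes\calI(\varphi)/\calI(\Phi)$.

\medskip
\step2 \emph{Its norm.} Fix $i\neq0$ and $0\leq g\in C_c^0(U_i)$. We claim that
\begin{equation} \label{Eq:Siu}
\varlimsup_{t\to-\infty}\int_{\{t<\psi<t+1\}}g|f_i|^2e^{-\Phi}\leq\int_Sg|f|^2e^{-\varphi}dV_\omega[\psi].
\end{equation}
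We may assume that $f_i\neq0$, so that $\varphi|_S$ is integrable on $S\cap U_i$. Let $\varphi_N$ be continuous functions decreasing to $\varphi$ near $\overline{U_i}$. By \eqref{Eq:Measure}, the inequality \eqref{Eq:Siu} holds with $\varphi_N$ in place of $\varphi$ on the left.

Put $m_N=\min\{1,\varphi_N-\varphi\}$, so that $e^{-\varphi}-e^{-\varphi_N}\leq m_Ne^{-\varphi}$. In $U_i$, the set $\{t<\psi<t+1\}$ lies in $\{|z'|<r\}$ with $r=Ce^{t/2p}$, and $e^{-\psi}\leq C'r^{-2p}$ on it. By H\"older's inequality and \eqref{Eq:Good}, the error made in replacing $\varphi$ by $\varphi_N$ is at most
\[
C\,M_r\big(|f_i|^2e^{-\varphi}m_N\big)\leq C''M_r(\varphi_N-\varphi)^{\frac\kappa{1+\kappa}} .
\]
The sub-mean value inequality in $z'$ gives
\[
\varlimsup_{r\to0}M_r(\varphi_N-\varphi)\leq C\int_{S\cap U_i}(\varphi_N-\varphi)\,d\lambda .
\]
The right hand side tends to $0$ as $N\to+\infty$, which proves \eqref{Eq:Siu}.

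Since $|\tilde f|^2\leq\sum\rho_i|f_i|^2$, we conclude that $\|[f]\|_\psi^2\leq\int_S|f|^2e^{-\varphi}dV_\omega[\psi]$. Let $F$ be given by Theorem \ref{MainThm:OT}. Sections of $\calI(\Phi)$ vanish on $S$, so $F|_S=f$.
\end{proof}

\section{Sharpness of the Constants and of the Hypotheses} \label{Sec:Ex}

In these examples, $(E,h)$ is the trivial line bundle. The optimality of the constants is already known in the pseudoconvex case (see \cite{GZ,XZ1,XZ2}). We include one example for completeness.

\begin{example}
Put $x=\log|z|^2$ on $\CC$ and $f=dz$. If $\delta=0$ or $A=+\infty$, take $\Omega=\{x<A\}$, $\psi=x$ and $\varphi=0$. Otherwise, take $\Omega=\CC$ and
\[
\psi=\sigma(x),\qquad\varphi=(1+\delta^{-1})(x-\sigma(x)),
\]
where $\sigma<A$ is smooth, increasing and concave, with $\sigma(x)=x$ for $x\leq A-\eps$, and $\eps>0$ is small. In both cases $(\mathrm H_\delta)$ holds, and $\calI(\Phi)$ is the ideal of the origin. The weights are radial, so $dz$ is the minimal extension.

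Up to a common factor, $\|f\|_\psi^2$ equals $1$ and $\int_{\Omega_a}|f|^2c(\psi)e^{-\Phi}$ equals $\int_{-\infty}^ac$. The integral over $\Omega$ equals $C_{c,\delta}$ in the first case. In the second case it equals $\int_\RR c(\sigma(x))e^{-(x-\sigma(x))/\delta}dx$, which tends to $C_{c,\delta}$ as $\eps\to0$. So the constants in Theorems \ref{MainThm:Open}, \ref{MainThm:OT} and \ref{MainThm:Sub} are optimal for every $\delta$ and every gain.
\end{example}

\begin{example}
The condition (K) cannot be replaced by the existence of a K\"ahler metric. Let $\Omega=\{\frac12<|z|<1\}\subset\CC^2$, $\psi=\log|z_2|^2$ and $\varphi=0$. The function $1/z_1$ is bounded on $\Omega\cap\{|z_2|<\frac14\}$. By Hartogs' theorem, no holomorphic function on $\Omega$ agrees with it on $\{z_2=0\}$.
\end{example}

Like \cite[Theorem 6.5]{XZ1} and \cite[Theorem 1.3]{XZ2}, Theorem \ref{MainThm:Open} requires the level $a$ to lie in the range where $c$ is non-decreasing. This restriction cannot be dropped, even on $\CC$.

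\begin{example}
Let $\Omega=\CC$, $\psi=\log|z|^2$ and $\varphi=\frac12\log(1+|z-1|^2)$. Let $c(t)=e^t(1+e^t)^{-3/2}$, which is a $0$-gain on $\RR$ (see \cite[Section 6.1]{XZ1}). As $a\to+\infty$, the constant in \eqref{Eq:Open} is $1+O(e^{-a/2})$. The weight
\[
W:=c(\psi)e^{-\Phi}=(1+|z|^2)^{-3/2}(1+|z-1|^2)^{-1/2}
\]
is comparable to $(1+|z|^2)^{-2}$, so every $L^2$ entire function is constant. Thus the only $L^2$ extension of the value $1$ at the origin has squared norm $I_*=\int_\CC Wd\lambda$.

Since $W(z)>W(-\bar z)$ for $\operatorname{Re}z>0$, the integral $b_a=\int_{\Omega_a}(\operatorname{Re}z)Wd\lambda$ has a positive limit as $a\to+\infty$. Also $n_a=\int_{\Omega_a}|z|^2Wd\lambda=O(a)$. For $f=1-(b_a/n_a)z$ and large $a$, we get
\[
\int_{\Omega_a}|f|^2Wd\lambda\leq I_*-\frac{b_a^2}{n_a}\leq I_*-\frac{\kappa}{a}
\]
with a constant $\kappa>0$. Hence \eqref{Eq:Open} fails for all large $a$.
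\end{example}

\end{document}
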